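\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diam}{diam}

\title[Luzin's condition (N) for flows]{Luzin's Condition (N) for Flows and Uniqueness of Trajectories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine exactly which pairs of an Orlicz--Sobolev class and a modulus of continuity force a vector field with bounded divergence to have a unique trajectory from almost every point. The same test decides Luzin's condition~(N) for the flow, the uniqueness of nonnegative integrable solutions of the continuity equation, and the autonomous problem in one more dimension. In the critical class $W^{1,n}$, H\"older continuity is sufficient, whereas a continuous divergence-free field can blow up a single point to a cube.
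\end{abstract}

\maketitle

\section{Introduction}
Throughout, $n\ge2$, and vector fields are bounded Borel functions. For a field $b\colon[0,1]\times\R^n\to\R^n$ we write $b_t=b(t,\cdot)$. A \emph{trajectory} of $b$ is an absolutely continuous curve $\gamma$ with $\gamma'(t)=b_t(\gamma(t))$ for almost every $t$.

A continuous mapping in $W^{1,n}$ may send a null set onto a cube. A H\"older continuous one satisfies \emph{Luzin's condition~(N)}, that is, it sends null sets to null sets; see \cite[Section~5 and Theorem~C]{MM}. No modulus of continuity is needed if $|Df|^n\log^\lambda(e+|Df|)$ is integrable for some $\lambda>n-1$, see \cite{KKM}. For $0\le\lambda<n-1$, Koskela, Mal\'y and Z\"urcher \cite{KMZ} proved that the modulus $\exp(-\mu\log^\alpha(1/t))$ yields condition~(N) if $\alpha=1-\frac\lambda{n-1}$, and they gave counterexamples for $\alpha<\frac{n-1-\lambda}n$.

For flows, this balance between integrability and continuity becomes a uniqueness problem. A Sobolev vector field with bounded divergence has a distinguished flow by the theory of DiPerna and Lions \cite{DL}, see also \cite{Amb}. The theory does not say whether almost every point has only one trajectory. For continuous fields, Alberti asked this in his survey of condition~(N) \cite{Alb}. Caravenna and Crippa \cite{CC} proved that the answer is positive in $W^{1,p}$ with $p>n$. Bru\`e, Colombo and De~Lellis \cite{BCD} extended this to derivatives in the Lorentz space $L^{n,1}$ and found counterexamples for $p<n$; see also \cite{PS} and, for nonnegative solutions of the continuity equation, \cite{BCK}. Kumar \cite{Kum} constructed H\"older continuous counterexamples for $p<n$. When no Sobolev bound is imposed, R.~Colombo and Kumar \cite{CK} have counterexamples for every modulus that violates Osgood's condition. These results leave the critical case $p=n$ undecided, and we know of no earlier treatment of it.

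We solve the problem for every doubling Young function $\Phi$ and every modulus of continuity $\omega$; the definitions are in Section~\ref{s:notation}. Let $\V(\Phi,\omega)$ be the class of fields $b\colon[0,1]\times\R^n\to\R^n$ with
\[
\int_0^1\bigl([b_t]_\omega+\|Db_t\|_\Phi+\|\dv b_t\|_\infty\bigr)\,dt<\infty .
\]
The answer involves the following version of the capacity of a ball of radius $\eps$:
\[
\capa_\Phi(\eps)=\inf\Bigl\{L^n+\int_\eps^L\Phi(|u'(s)|)\,s^{n-1}\,ds\Bigr\}.
\]
The infimum is over all $L>\eps$ and all absolutely continuous $u\colon[\eps,L]\to\R$ with $u(L)-u(\eps)\ge1$.

\begin{theorem}\label{t:main}
The following statements are equivalent.
\begin{enumerate}
\item[(a)] $\displaystyle\sum_{k}\capa_\Phi\bigl(2^k\omega^{-1}(2^{-k})\bigr)^{1/n}=\infty$, the sum being over all large integers $k$.
\item[(b)] For every $b\in\V(\Phi,\omega)$, almost every point of $\R^n$ is the initial point of exactly one trajectory.
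\item[(c)] The flow of every $b\in\V(\Phi,\omega)$ satisfies condition~(N): if $|N|=0$ and $0\le t\le1$, then $\{\gamma(t):\gamma\text{ is a trajectory},\ \gamma(0)\in N\}$ is a null set.
\item[(d)] For every $b\in\V(\Phi,\omega)$ and every nonnegative $\rho_0\in L^1(\R^n)$, the equation $\partial_t\rho+\dv(b\rho)=0$ has at most one nonnegative solution in $L^\infty(0,1;L^1(\R^n))$ with initial value $\rho_0$.
\item[(e)] For every autonomous field $b\colon\R^{n+1}\to\R^{n+1}$ such that $[b]_\omega$, $\|Db\|_\Phi$ and $\|\dv b\|_\infty$ are finite, almost every point of $\R^{n+1}$ is the initial point of exactly one trajectory.
\end{enumerate}
\end{theorem}

In the usual scales the test takes the following form. The formulas for $\omega$ are meant for small $t$, and $\mu>0$ is arbitrary.

\begin{corollary}\label{c:scales}
\leavevmode
\begin{enumerate}
\item[(i)] Let $\Phi(t)=t^n\log^\lambda(e+t)$ with $0\le\lambda<n-1$. Then {\rm(a)--(e)} hold for every H\"older modulus. For $\omega(t)=\exp(-\mu\log^\alpha(1/t))$, $0<\alpha<1$, they hold if and only if $\alpha\ge\frac{n-1-\lambda}n$.
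\item[(ii)] For $\Phi(t)=t^n\log^{n-1}(e+t)$ and $\omega(t)=\exp(-\mu(\log\log(1/t))^\alpha)$, $\alpha>0$, they hold if and only if $\alpha\ge\frac{n-1}n$.
\item[(iii)] For $\Phi(t)=t^p$, $1\le p<n$, and $\omega(t)=t\log^\beta(1/t)$, $\beta>0$, they hold if and only if $\beta\le\frac n{n-p}$.
\item[(iv)] If $\Phi(t)=t^p$ with $p>n$, or $\Phi(t)=t^n\log^\lambda(e+t)$ with $\lambda>n-1$, then they hold for every $\omega$.
\end{enumerate}
\end{corollary}

Part~(i) with $\lambda=0$ settles the critical case. The thresholds in (i) and (ii) are the exponents at which the examples for mappings in \cite[Section~4]{KMZ} stop. For time-dependent fields, (iv) is contained in \cite{CC,BCD}. For uniformly continuous autonomous fields in $\R^m$, $m\ge3$, we obtain that $Db\in L^p$ guarantees uniqueness almost everywhere exactly when $p>m-1$. Autonomous counterexamples were known for $p<m-1$, see \cite{GS,Kum}.

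When the series converges, condition~(N) fails already for a one-point set.

\begin{example}\label{e:main}
Suppose that (a) fails. Then there is a field $b\colon\R\times\R^n\to\R^n$, supported in $[0,1]\times[-1,1]^n$ and with $\dv b_t=0$, that has the following properties. It has modulus of continuity $C\omega$ in all $n+1$ variables, it belongs to $W^{1,1}(\R^{n+1};\R^n)$, and
\[
\int_{\R^n}\Phi\bigl(|\partial_tb|+|Db_t|\bigr)\,dx\le C\qquad\text{for almost every }t.
\]
For every $y\in[-1,1]^n$ there is a trajectory $\gamma$ with $\gamma(0)=0$ and $\gamma(1)=y$.
\end{example}

Statement (d) concerns nonnegative solutions only. We do not know the corresponding test for solutions that change sign.

Several ideas come from earlier work. The comparison of an arbitrary trajectory with a DiPerna--Lions trajectory, through an estimate that is weighted at one point only, is from \cite{CC,BCD}. Osgood and Sobolev conditions were combined in \cite{LL} in order to construct the distinguished flow. Translating the cubes of a Cantor set is the mechanism of \cite{Kum}, and moving many generations at once is an idea of \cite{CK}. The recursion in Section~\ref{s:densities} is modelled on \cite{BCK,CK}. The use of capacitary profiles to move small sets at low cost is as in \cite{MM,KMZ}. What we add is a family of extremal profiles which gives the best oscillation estimate and also dictates the speed of each generation in the example. This is why the two halves of the theorem match.

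Section~\ref{s:notation} fixes the notation. In Section~\ref{s:unique} we show that (a) implies (b), (c) and (d), and we compute the series for Corollary~\ref{c:scales}. Example~\ref{e:main}, which refutes (b) and (c) when (a) fails, is built in Section~\ref{s:example}. Section~\ref{s:auto} proves the equivalence of (a) and (e), and Section~\ref{s:densities} shows that (d) implies (a).

\section{Notation and preliminaries}\label{s:notation}
We write $B(x,r)$ for the open ball and $Q(x,r)=\{y:|y-x|_\infty<r\}$ for the open cube with center $x$ and \emph{radius} $r$. Unless we say otherwise, the positive constants $C$ and $c$ depend only on $n$, $\Phi$ and $\omega$.

\begin{definition}[modulus of continuity]
A \emph{modulus of continuity} is a continuous, strictly increasing function $\omega\colon[0,\infty)\to[0,\infty)$ such that $\omega(0)=0$ and $\omega(t)/t$ is nonincreasing. We set $[u]_\omega=\sup_{x\ne y}|u(x)-u(y)|/\omega(|x-y|)$.
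\end{definition}

\begin{definition}[Young function]
A \emph{doubling Young function} is a convex function $\Phi\colon[0,\infty)\to[0,\infty)$, not identically zero, with $\Phi(0)=0$ and $\Phi(2t)\le C\Phi(t)$. We set $\|g\|_\Phi=\inf\{a>0:\int\Phi(|g|/a)\le1\}$.
\end{definition}

For such a function there is $q$ with $\Phi(at)\le Ca^q\Phi(t)$ for $a\ge1$.

\begin{definition}[effective modulus]
For $R,r,s>0$ let
\begin{align*}
\varphi_R(s)&=\sup\{\tau\ge0:\ s^{n-1}\Phi(\tau)\le R^{n-1}\tau\}\in[0,\infty],\\
w_R(r)&=\inf_{0<\rho\le r}\Bigl\{\omega(\rho)+\int_\rho^r\varphi_R(s)\,ds\Bigr\},\\
\omega_\Phi(r)&=\inf_{R>0}\bigl\{w_R(r)+R^{1-n}r^n\bigr\},
\end{align*}
and $w_R(0)=\omega_\Phi(0)=0$. We call $\omega_\Phi$ the \emph{effective modulus}.
\end{definition}

One may think of $w_R$ as the highest radial profile below $\omega$ that spends at most $R^{n-1}$ units of energy per unit of height. The function $\varphi_R(s)$ is nondecreasing in $R/s$ and depends on this ratio only. Since $\Phi(\tau)/\tau$ is continuous and nondecreasing,
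\begin{align}
s^{n-1}\Phi(\tau)&\le R^{n-1}\tau&&\text{if }0\le\tau\le\varphi_R(s),\label{cheap}\\
\tau&\le\varphi_R(s)+R^{1-n}s^{n-1}\Phi(\tau)&&\text{for all }\tau\ge0.\label{young}
\end{align}

We use two results from the theory of transport equations. In both, $b$ is a bounded Borel field on $[0,1]\times\R^m$.

\begin{theorem}[\cite{DL,Amb}]\label{t:DL}
Suppose that $b\in L^1(0,1;W^{1,1}_{\rm loc})$ and $\dv b\in L^1(0,1;L^\infty)$. Then there are a Borel mapping $X\colon[0,1]\times\R^m\to\R^m$ and a constant $A$ such that $X(\cdot,x)$ is a trajectory starting at $x$ for almost every $x$, and $|\{x:X(t,x)\in E\}|\le A|E|$ for all $t$ and all Borel sets $E$.
\end{theorem}

\begin{theorem}[superposition principle, {\cite[Lemma~8.1.2 and Theorem~8.2.1]{AGS}}]\label{t:super}
Let $\rho\in L^\infty(0,1;L^1)$ be a nonnegative distributional solution of $\partial_t\rho+\dv(b\rho)=0$ with initial value $\rho_0$. Then there is a finite measure on the set of trajectories whose image under $\gamma\mapsto\gamma(t)$ is $\rho_t\,dx$ for $t=0$ and for almost every $t$.
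\end{theorem}

Let $M$ denote the Hardy--Littlewood maximal operator in $\R^n$. As $n\ge2$, its weak type estimate gives Kolmogorov's inequality
\begin{equation}\label{kolm}
\int_K(Mg)^{1/n}\,dx\le C|K|^{1-1/n}\|g\|_1^{1/n}.
\end{equation}

\section{Modulus of continuity and uniqueness of trajectories}\label{s:unique}
The main result of this section is stated in terms of the effective modulus. Lemma~\ref{l:series} will identify its hypothesis with (a).

\begin{theorem}\label{t:unique}
Suppose that
\begin{equation}\label{osgood}
\int_0^1\frac{dr}{\omega_\Phi(r)}=\infty.
\end{equation}
Then statements {\rm(b)}, {\rm(c)} and {\rm(d)} of Theorem~\ref{t:main} hold.
\end{theorem}

\subsection{Key estimates}
\begin{lemma}\label{l:profile}
Let $R,r>0$.
\begin{enumerate}
\item[(i)] We have $0<w_R(r)\le\omega(r)$, and $w_R(r)$ is nondecreasing in $r$ and in $R$. The quotients $w_R(r)/r$ and $w_R(r)/R$ are nonincreasing in $r$ and in $R$, respectively. In particular, $w_R$ is locally Lipschitz on $(0,\infty)$, and $w_R'(r)\le w_R(r)/r$ almost everywhere.
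\item[(ii)] If $r<r'$, then $w_R(r')-w_R(r)\le\int_r^{r'}\varphi_R$. Moreover,
\[
\int_0^r\Phi(w_R'(s))\,s^{n-1}\,ds\le R^{n-1}w_R(r).
\]
\item[(iii)] The function $\omega_\Phi$ is nondecreasing and $\omega_\Phi(r)/r$ is nonincreasing. There is a unique $R(r)$ with $R(r)^{n-1}w_{R(r)}(r)=r^n$. It increases with $r$, and
\[
w_{R(r)}(r)\le\omega_\Phi(r)\le2w_{R(r)}(r).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The choice $\rho=r$ gives $w_R\le\omega$. As $\varphi_R\ge1$ near $0$, we have $w_R(r)>0$. Monotonicity in $R$ is clear. For monotonicity in $r$, note that a competitor $\rho\in(r,r']$ for $w_R(r')$ gives at least $\omega(r)\ge w_R(r)$. If $0<\theta\le1$, then $\omega(\theta\rho)\ge\theta\omega(\rho)$ and $\varphi_{\theta R}(\theta s)=\varphi_R(s)$. Hence
\begin{equation}\label{scaling}
w_{\theta R}(\theta r)\ge\theta w_R(r).
\end{equation}
Together with monotonicity, this proves the rest of (i).

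The first claim in (ii) follows by using the same $\rho$ for $r$ and $r'$. It shows that $w_R'\le\varphi_R$ almost everywhere, and so the second claim follows from \eqref{cheap}.

The first sentence of (iii) follows from (i) and \eqref{scaling}. By (i), the function $R^{n-1}w_R(r)r^{-n}$ is strictly decreasing in $r$, and as a function of $R$ it increases continuously and strictly from $0$ to $\infty$. This gives $R(r)$ and its monotonicity. In the definition of $\omega_\Phi(r)$, both terms equal $w_{R(r)}(r)$ for $R=R(r)$. One of them is at least that large for any other $R$.
\end{proof}

\begin{lemma}\label{l:osc}
Let $B\subset\R^n$ be a closed ball of radius $r$, and let $u\in W^{1,1}(B;\R^d)$ satisfy $[u]_\omega\le1$ and $\int_B\Phi(|Du|)\le mr^n$, where $m\ge1$. Then
\[
\diam u(B)\le Cm^{1/n}\omega_\Phi(r).
\]
\end{lemma}

\begin{proof}
Let $y\in B$, $R>0$ and $0<\rho\le r/2$. By \cite[Lemma~7.16]{GT}, the mean value $u_B$ satisfies $|u(y')-u_B|\le C\int_B|Du(z)||z-y'|^{1-n}\,dz$ for almost every $y'\in B$. We average over $y'\in B\cap B(y,2\rho)$ and obtain
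\[
|u(y)-u_B|\le\omega(2\rho)+C\int_B|Du|\,\sigma^{1-n}\,dz,\qquad\sigma=\max\{|z-y|,2\rho\}.
\]
This is the version for mean values of \cite[Lemma~3.1]{KMZ}. By \eqref{young} with $s=\sigma$, the last integral is at most
\[
C\rho\,\varphi_R(2\rho)+C\int_{2\rho}^{2r}\varphi_R+R^{1-n}mr^n\le C\int_\rho^{2r}\varphi_R+R^{1-n}mr^n.
\]
Thus
\[
\diam u(B)\le C\Bigl(\omega(\rho)+\int_\rho^{2r}\varphi_R+R^{1-n}mr^n\Bigr).
\]
The same inequality holds for $r/2<\rho\le2r$, since then $\diam u(B)\le\omega(2r)\le4\omega(\rho)$. We take the infimum over $\rho$ and write $r'=2m^{1/n}r$. This gives $\diam u(B)\le C(w_R(r')+R^{1-n}(r')^n)$. The infimum over $R$ of the right-hand side is $C\omega_\Phi(r')\le2Cm^{1/n}\omega_\Phi(r)$.
\end{proof}

\subsection{The series and Osgood's integral}
\begin{lemma}\label{l:series}
Statement {\rm(a)} is equivalent to \eqref{osgood}.
\end{lemma}

\begin{proof}
Let $\rho_k=\omega^{-1}(2^{-k})$ and $r_k=2^{-k}\capa_\Phi(2^k\rho_k)^{1/n}$. By scaling,
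\begin{equation}\label{rk}
r_k^n=\inf\Bigl\{L^n+\int_{\rho_k}^L\Phi(|u'|)s^{n-1}\,ds:\ L>\rho_k,\ u(L)-u(\rho_k)\ge2^{-k}\Bigr\}.
\end{equation}
We claim that
\begin{equation}\label{twosided}
\omega_\Phi(2r_k)\ge2^{-k}\qquad\text{and}\qquad\omega_\Phi(r_k/2)<4\cdot2^{-k}.
\end{equation}

For the first inequality, set $r=2r_k$ and take a competitor $(L,u)$ in \eqref{rk} whose value is at most $r^n$. Let $R>0$ and $0<\rho\le r$. If $\rho\ge\rho_k$, then $\omega(\rho)\ge2^{-k}$. Otherwise \eqref{young} gives
\[
2^{-k}\le\int_{\rho_k}^L|u'|\le\int_\rho^r\varphi_R+R^{1-n}r^n.
\]
Hence $2^{-k}\le w_R(r)+R^{1-n}r^n$ for every $R$.

Suppose that the second inequality fails, and set $r=r_k/2$ and $w=w_{R(r)}$. Then $w(r)\ge2\cdot2^{-k}$, while $w(\rho_k)\le2^{-k}$. So $(r,w)$ is a competitor in \eqref{rk}, and Lemma~\ref{l:profile}(ii) yields $r_k^n\le2r^n<r_k^n$. This contradiction proves \eqref{twosided}.

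By \eqref{twosided}, the length $m_k$ of the interval $\{\omega_\Phi<2^{-k}\}$ lies between $r_{k+2}/2$ and $2r_k$. By the layer cake formula, \eqref{osgood} is equivalent to $\sum2^km_k=\infty$. This means that $\sum2^kr_k=\infty$, which is (a).
\end{proof}

\subsection{Proof of Theorem~\ref{t:unique}}
Let $b\in\V(\Phi,\omega)$ and set
\[
H(t)=1+[b_t]_\omega+\|Db_t\|_\Phi,\qquad G(t,x)=H(t)\Bigl(1+M\bigl[\Phi(|Db_t|/H(t))\bigr](x)\Bigr)^{1/n}.
\]
We apply Lemma~\ref{l:osc} to $b_t/H(t)$ on the closed ball with center $x$ and radius $|x-y|$. For almost every $t$ we obtain
\begin{equation}\label{onesided}
|b_t(x)-b_t(y)|\le C\,G(t,x)\,\omega_\Phi(|x-y|)\qquad\text{for all }x\ne y.
\end{equation}
By \eqref{kolm}, the function $G$ is integrable over $[0,1]\times K$ for each compact set $K$. Let $X$ be as in Theorem~\ref{t:DL}. Since $b$ is bounded, Fubini's theorem shows that for almost every $x$ the curve $z=X(\cdot,x)$ is a trajectory with $\int_0^1G(t,z(t))\,dt<\infty$.

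Let $\gamma$ be any trajectory starting at such a point $x$, and let $\delta=|\gamma-z|$. By \eqref{onesided} we have $\delta'\le CG(t,z(t))\,\omega_\Phi(\delta)$ almost everywhere on $\{\delta>0\}$. If $\delta$ were positive on an interval $(t_0,t_1]$ with $\delta(t_0)=0$, we would get
\[
\int_0^{\delta(t_1)}\frac{dr}{\omega_\Phi(r)}\le C\int_0^1G(t,z(t))\,dt<\infty,
\]
contrary to \eqref{osgood}. Thus $\gamma=z$, and (b) holds.

For (c), we apply (b) to the field $-t\,b(t-ts,x)$, $0\le s\le1$, whose flow from Theorem~\ref{t:DL} we denote by $Y$. Outside a null set, a point $y$ can be the value $\gamma(t)$ of a trajectory with $\gamma(0)\in N$ only if $Y(1,y)\in N$. The set of these $y$ is null.

In (d), the measure from Theorem~\ref{t:super} is carried by the curves $X(\cdot,x)$, because of (b) and the absolute continuity of $\rho_0\,dx$. So $\rho_t\,dx$ is the image of $\rho_0\,dx$ under $X(t,\cdot)$ for almost every $t$.\qed

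\subsection{The series in the usual scales}
We now verify that (a) holds exactly as stated in Corollary~\ref{c:scales}. Write $\eps_k=2^k\omega^{-1}(2^{-k})$. This sequence is nonincreasing, and (a) is trivial unless it tends to zero. So we consider small $\eps$.

For $\Phi(t)=t^p$ with $p<n$ we have $\capa_\Phi(\eps)\approx\eps^{n-p}$. The upper bound comes from $L=2\eps$ and a linear $u$, and the lower bound from H\"older's inequality. In (iii) we have $\eps_k\approx k^{-\beta}$, so the terms of the series are comparable to $k^{-\beta(n-p)/n}$. For $p>n$, H\"older's inequality shows that $\capa_\Phi\ge c$.

Now let $\Phi(t)=t^n\log^\lambda(e+t)$ with $\lambda\ge0$, and set
\[
\Lambda(\eps)=\int_\eps^{1/2}\frac{ds}{s\log^{\lambda/(n-1)}(1/s)}.
\]
We claim that $\capa_\Phi(\eps)\ge c\Lambda(\eps)^{1-n}$. It suffices to consider competitors with $L<1/2$. The set where $|u'|\le s^{-1/2}/4$ contributes less than $1/2$ to $\int|u'|$. On the remaining set, $\log(e+|u'|)\ge c\log(1/s)$. Hence, by H\"older's inequality,
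\[
\frac12\le C\Bigl(\int_\eps^L\Phi(|u'|)s^{n-1}\,ds\Bigr)^{1/n}\Lambda(\eps)^{(n-1)/n},
\]
which proves the claim. For $\lambda>n-1$ the function $\Lambda$ is bounded, and (iv) follows.

For $\lambda\le n-1$ we have $\Lambda(\eps)\to\infty$ as $\eps\to0$. Choose $L=1/\Lambda(\eps)$ and $u(s)=-2\Lambda(s)/\Lambda(\eps)$. For small $\eps$ we have $L>\eps$, $\Lambda(L)\le\Lambda(\eps)/2$ and $0\le u'(s)\le1/s$. So $(L,u)$ is a competitor, and its value is at most $C\Lambda(\eps)^{1-n}$. Consequently,
\[
\capa_\Phi(\eps)\approx
\begin{cases}
\log^{-(n-1-\lambda)}(1/\eps),&\lambda<n-1,\\
(\log\log(1/\eps))^{-(n-1)},&\lambda=n-1.
\end{cases}
\]
In (i) we have $\log(1/\eps_k)\approx k^{1/\alpha}$, and $\log(1/\eps_k)\le Ck$ for a H\"older modulus. In (ii) we have $\log\log(1/\eps_k)\approx k^{1/\alpha}$. The stated thresholds follow.

\section{Example}\label{s:example}
In this section we assume that (a) fails and construct the field of Example~\ref{e:main}. For $j\ge0$ we set
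\[
h_j=2^{-j},\quad R_j=R(h_j),\quad w_j=w_{R_j},\quad v_j=w_j(h_j),\quad\tau_j=\frac{h_j}{v_j},\quad I_j=\int_0^{h_j}\frac{dr}{\omega_\Phi(r)}.
\]
By Lemma~\ref{l:series}, the numbers $I_j$ are finite and tend to zero. Lemma~\ref{l:profile} gives
\begin{equation}\label{facts}
\begin{gathered}
w_{j+1}\le w_j,\qquad v_{j+1}\ge v_j/4,\qquad R_j^{n-1}v_j=h_j^n,\\
w_j\ge\omega_\Phi/2\ \text{ on }[0,h_j],\qquad\sum_{i\ge j}\tau_i\le4I_j.
\end{gathered}
\end{equation}

\subsection{Definition of the vector field}
Let $\Sigma=\{-1,1\}^n$. Our trajectories will be the curves $\sum_jd_j(t)\sigma_j$ with $\sigma_j\in\Sigma$, where $d_j$ grows from $0$ to $h_j$. With Section~\ref{s:densities} in mind, we allow some freedom in the choice of these functions.

\begin{definition}[schedule]
A \emph{schedule} is a sequence of nondecreasing Lipschitz functions $d_j\colon\R\to[0,h_j]$, $j\ge1$, such that $d_j'\le w_j(d_j)$ and
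\begin{equation}\label{nest}
w_j(d_{j+1}(t))\le\tfrac1{64}\,w_j(d_j(t))\qquad\text{whenever }d_j(t)<h_j.
\end{equation}
We put $d_j'(t)=0$ where the derivative does not exist.
\end{definition}

Fix a schedule and write $V_j=w_j(d_j)$. For a given time, let $J\le\infty$ be the first index with $d_J<h_J$. Then $d_j'=0$ for $j<J$. If $d_j<h_j$, then \eqref{nest} gives
\begin{equation}\label{nest2}
w_j(4d_{j+1})\le V_j/16,
\end{equation}
and so $4d_{j+1}\le d_j$. Thus $d_j<h_j$ for all $j\ge J$, and
\begin{equation}\label{decay}
V_{j+1}\le V_j/64\quad\text{for }j\ge J,\qquad\sum_{j\ge J}V_j\le2\omega(1).
\end{equation}
For all $j$ we have $2d_{j+1}\le d_j$. Given $\sigma=(\sigma_1,\dots,\sigma_j)\in\Sigma^j$, let
\[
x_\sigma(t)=\sum_{i=1}^jd_i(t)\sigma_i,\qquad K_\sigma(t)=Q(x_\sigma(t),d_j(t)).
\]
The $2^n$ cubes of generation $j+1$ whose indices extend $\sigma$ are pairwise disjoint. They lie in $Q(x_\sigma,2d_{j+1})\subset K_\sigma$. Hence the cubes of each generation are pairwise disjoint subsets of $Q(0,1)$.

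Take a smooth function $\zeta$ with compact support in $Q(0,1)$ and $\zeta=1$ near the closure of $Q(0,1/2)$. For $e\in\Sigma$, the field $W_e$ with components
\[
W_e^i(x)=\frac1{n-1}\sum_{l=1}^n\partial_l\bigl(\zeta(x)(e_ix_l-e_lx_i)\bigr)
\]
is divergence-free. It is supported in $Q(0,1)$ and equals $e$ near the closure of $Q(0,1/2)$.

We shall move $x_\sigma$ by a sum of copies of $W_{\sigma_j}$ of different radii $s$, where $s$ runs through the powers of $2$. Let $\chi(u)=\min\{1,\max\{0,u-1\}\}$. For $d>0$ set
\begin{gather*}
\delta_j(s)=w_j(s)-w_j(s/2),\qquad\chi_{j,s}(d)=\chi\Bigl(\frac ds\Bigr)\chi\Bigl(\frac{16w_j(s)}{w_j(d)}\Bigr),\\
Z_j(d)=\sum_s\delta_j(s)\chi_{j,s}(d).
\end{gather*}
Then
\begin{equation}\label{Z}
w_j(d)/8\le Z_j(d)\le w_j(d).
\end{equation}
The upper bound holds because only $s<d$ contribute. For the lower bound, let $s_1$ be the largest power of $2$ with $s_1\le d/2$, and let $s_2$ be the largest with $w_j(s_2)<w_j(d)/8$. Then $w_j(s_1)\ge w_j(d)/4$, and $\chi_{j,s}(d)=1$ for $s_2<s\le s_1$. These terms sum to $w_j(s_1)-w_j(s_2)\ge w_j(d)/8$.

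We define
\[
a_{j,s}(t)=d_j'(t)\,\frac{\delta_j(s)\chi_{j,s}(d_j(t))}{Z_j(d_j(t))},
\]
with $a_{j,s}(t)=0$ if $d_j(t)=0$. By \eqref{Z},
\begin{equation}\label{amp}
0\le a_{j,s}\le8\delta_j(s),\qquad\sum_sa_{j,s}=d_j'\le V_j.
\end{equation}
The field of the schedule is
\begin{equation}\label{field}
b(t,x)=\sum_{j\ge1}\ \sum_{\sigma\in\Sigma^j}\ \sum_sa_{j,s}(t)\,W_{\sigma_j}\Bigl(\frac{x-x_\sigma(t)}s\Bigr).
\end{equation}
We call a term \emph{active} at time $t$ if $a_{j,s}(t)>0$, and we then call $P=Q(x_\sigma(t),s)$ an active cube. An active term satisfies $j\ge J$, $s<d_j$ and $w_j(s)>V_j/16$. So \eqref{nest2} gives
\begin{equation}\label{range}
4d_{j+1}<s<d_j.
\end{equation}
In particular, $P\subset K_\sigma$, and all later descendants of $K_\sigma$ lie in the concentric half $Q(x_\sigma,s/2)$ of $P$. It follows that
\begin{equation}\label{tree}
\text{two active cubes are disjoint, or one lies in the concentric half of the other.}
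\end{equation}
At any point, at most one $\sigma$ of each generation contributes to \eqref{field}. By \eqref{decay} and \eqref{amp}, the series converges absolutely and $|b|\le C$. Clearly $b_t=0$ outside $Q(0,1)$.

\subsection{The flow blows up a point}\label{ss:point}
Let $\sigma_1,\sigma_2,\ldots\in\Sigma$ and $\gamma(t)=\sum_jd_j(t)\sigma_j$. The distance in the maximum norm from $\gamma(t)$ to $x_{(\sigma_1,\dots,\sigma_j)}(t)$ is at most $2d_{j+1}(t)$. By \eqref{amp} and \eqref{range}, generation $j$ contributes exactly $d_j'(t)\sigma_j$ to $b(t,\gamma(t))$. Hence $\gamma$ is a trajectory.

It remains to find a schedule that runs from $0$ to $h_j$ in finite time. Let $\beta(u)=\min\{1,\sqrt{2-2u}\}$ for $0\le u\le1$. This factor only serves to stop the motion gently. Since $\int_{1/2}^1du/\beta(u)=1$, we obtain from \eqref{facts} that
\[
S_j:=\int_0^{h_j}\frac{dr}{w_j(r)\beta(r/h_j)}\le2I_j+2\tau_j\le10I_j.
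\]
We define $D_j\colon\R\to[0,h_j]$ by $D_j=0$ on $(-\infty,0]$, by $D_j=h_j$ on $[S_j,\infty)$, and by
\[
\int_0^{D_j(t)}\frac{dr}{w_j(r)\beta(r/h_j)}=t\qquad\text{for }0\le t\le S_j.
\]
Then $D_j'=w_j(D_j)\beta(D_j/h_j)$. On $[0,h_{j+1}]$ we have $w_{j+1}\le w_j$ and $\beta(r/h_j)=1$, and therefore $D_{j+1}\le D_j$. Now set
\begin{equation}\label{schedule}
t_j=200\sum_{1\le i<j}\tau_i,\qquad d_j(t)=D_j(t-t_j).
\end{equation}

Let us check \eqref{nest}. Suppose that $d=d_j(t)<h_j$, and let $\tilde d=d_j(t-200\tau_j)$. Then $d_{j+1}(t)\le\tilde d$. If we had $w_j(\tilde d)>w_j(d)/64$, then $\tilde d>0$ and
\[
200\tau_j=\int_{\tilde d}^d\frac{dr}{w_j(r)\beta(r/h_j)}\le\frac{64}{w_j(d)}\int_0^d\frac{dr}{\beta(r/h_j)}\le\frac{192\,d}{w_j(d)}\le192\,\tau_j,
\]
which is absurd. Thus \eqref{schedule} is a schedule.

By \eqref{facts}, all $d_j$ vanish for $t\le0$ and equal $h_j$ for $t\ge T:=1000I_1$. So $b$ vanishes outside $[0,T]\times Q(0,1)$. Every point of $[-1,1]^n$ has the form $\sum h_j\sigma_j$, and hence it is reached at time $T$ by a trajectory that starts at the origin.

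\subsection{Integrability of the derivative}\label{ss:energy}
In this subsection and the next, the schedule is arbitrary and the time is fixed. For the active cube $P$ of the term $(j,\sigma,s)$ let $g_P=\delta_j(s)/s$, and set
\[
g=\sum_{P\text{ active}}g_P\one_P.
\]
We shall prove that
\begin{equation}\label{energy}
\int_{\R^n}\Phi(g)\,dx\le C.
\end{equation}

By Lemma~\ref{l:profile}(ii) we have $2g_P\le\varphi_{R_j}(s/2)$. So \eqref{cheap} gives $s^n\Phi(g_P)\le2^nR_j^{n-1}\delta_j(s)$. We sum over $s<d_j$, over the $2^{nj}$ indices $\sigma$, and over $j\ge J$. Using \eqref{facts}, \eqref{decay} and $V_J\le v_J$, we obtain
\begin{equation}\label{sumP}
\sum_P|P|\,\Phi(g_P)\le C\sum_{j\ge J}2^{nj}R_j^{n-1}V_j=C\sum_{j\ge J}\frac{V_j}{v_j}\le C\sum_{i\ge0}16^{-i}.
\end{equation}
By \eqref{tree} and induction, the points of $P$ that lie in at least $k$ smaller active cubes form a set of measure at most $2^{-nk}|P|$. In particular, almost every $x$ lies in only finitely many active cubes $P_0\subset P_1\subset\cdots$. Convexity and the doubling property give
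\[
\Phi(g(x))\le\sum_k\frac{\Phi\bigl(2(k+1)^2g_{P_k}\bigr)}{2(k+1)^2}\le C\sum_k(k+1)^{2q}\,\Phi(g_{P_k}).
\]
After integration, the right-hand side is at most $C\sum_P|P|\Phi(g_P)\sum_k(k+1)^{2q}2^{-nk}$. Now \eqref{energy} follows from \eqref{sumP}.

By \eqref{amp}, the absolute values of the spatial derivatives of the terms in \eqref{field} sum to at most $Cg$, which is integrable. So the series may be differentiated term by term. We conclude that $\dv b_t=0$ and $\int\Phi(|Db_t|)\,dx\le C$.

\subsection{Modulus of continuity}\label{ss:modulus}
Given $h>0$, write $b=b^++b^-$, where $b^+$ is the sum of the terms with $s\ge h$. This is a finite sum, since $s<h_j$ for active terms. The derivative of a term is supported in its cube minus the concentric half. By \eqref{tree} these sets are pairwise disjoint. Therefore
\begin{equation}\label{plus}
|Db_t^+|\le C\max_{j,\,s\ge h}\frac{\delta_j(s)}s\le C\,\frac{\omega(h)}h.
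\end{equation}
Let $j$ be the first generation that has an active term with $s<h$, if there is one. By \eqref{amp}, its terms with $s<h$ contribute at most $Cw_j(h)\le C\omega(h)$ at each point. By \eqref{range} we have $d_{j+1}<h$. So, by \eqref{decay}, all later generations together contribute at most $CV_{j+1}\le C\omega(h)$. Hence
\begin{equation}\label{minus}
|b^-|\le C\omega(h).
\end{equation}
Taking $h=|x-y|$ in \eqref{plus} and \eqref{minus}, we see that $[b_t]_\omega\le C$.

\subsection{Regularity in time}
We return to the schedule \eqref{schedule}. Since $w_j'(r)\le w_j(r)/r$ and $|\beta\beta'|\le1$, the function $d_j'$ is locally Lipschitz where $d_j>0$, and $|d_j''|\le2V_j^2/d_j$ there. Similarly, $|\chi_{j,s}'(d)|\le4/d$ and $|Z_j'(d)|\le4w_j(d)/d$. Consequently each $a_{j,s}$ is Lipschitz, and by \eqref{Z},
\begin{equation}\label{adot}
|a_{j,s}'|\le C\,\delta_j(s)\,\frac{V_j}{d_j}.
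\end{equation}
At almost every time, $a_{j,s}'=0$ for all terms that are not active.

The time derivative of an active term has two parts. One comes from the motion of the center. As $|x_\sigma'|\le C$, it obeys the same bounds as the spatial derivative and has the same support. The other part is $a_{j,s}'W_{\sigma_j}$, which is at most $Cg_P\one_P$ by \eqref{adot}, \eqref{range} and $V_j\le C$. So $b\in W^{1,1}(\R^{n+1};\R^n)$ and $|\partial_tb|\le Cg$. The integral bound in Example~\ref{e:main} now follows from \eqref{energy}.

Only generations $j\ge J$ with $d_j>h$ contribute to $b^+$. For these, $V_j/d_j\le\omega(h)/h$. By \eqref{adot} and \eqref{decay},
\[
|\partial_tb^+|\le C\,\frac{\omega(h)}h+C\sum_{j\ge J,\ d_j>h}\frac{V_j^2}{d_j}\le C\,\frac{\omega(h)}h.
\]
Together with \eqref{plus} and \eqref{minus}, this shows that $b$ has modulus of continuity $C\omega$ in $(t,x)$. Replacing $b$ by $Tb(Tt,x)$ completes the construction of Example~\ref{e:main}.

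The example violates (c) with $N=\{0\}$. It also refutes (b). Indeed, the field $-b(1-t,x)$ has a trajectory from each point of $[-1,1]^n$ to the origin, whereas its flow $X$ from Theorem~\ref{t:DL} satisfies $X(1,x)\ne0$ for almost every $x$. So almost every point of the cube has at least two trajectories.

\section{Autonomous vector fields}\label{s:auto}
\begin{theorem}
Statements {\rm(a)} and {\rm(e)} of Theorem~\ref{t:main} are equivalent.
\end{theorem}

\begin{proof}
Suppose first that (a) fails, and let $b$ be as in Example~\ref{e:main}. The autonomous field $-2(1,b(x_0,x))$ on $\R\times\R^n$ is divergence-free and belongs to the class in (e). From each point of $[1,2]\times[-1,1]^n$ it has a trajectory that lies on the line $\R\times\{0\}$ at time $1$. For almost every initial point, the flow from Theorem~\ref{t:DL} misses this line at time $1$. So (e) fails.

Now assume (a), and hence \eqref{osgood}. Let $b$ be as in (e). In the rest of the proof, constants may depend on $b$. For $1\le i\le n+1$, let $M_i$ be the $n$-dimensional maximal operator in the hyperplanes on which $x_i$ is constant, and set
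\[
G_i=\bigl(1+M_i[\Phi(|Db|)]\bigr)^{1/n}.
\]
On almost all of these hyperplanes, $b$ is a Sobolev mapping whose derivative is the restriction of $Db$. We put $G_i=\infty$ on the others. By \eqref{kolm} and Fubini's theorem, $G_i$ is locally integrable. Lemma~\ref{l:osc}, applied to a multiple of $b$, gives
\begin{equation}\label{slice}
|b(x)-b(y)|\le CG_i(x)\,\omega_\Phi(|x-y|)\qquad\text{if }x_i=y_i\text{ and }x\neq y.
\end{equation}

Let $X$ be as in Theorem~\ref{t:DL}. For almost every $x$, the functions $G_i$ and $|Db|$ are integrable along $z=X(\cdot,x)$. Let $b^k$ be mollifications of $b$. After passing to a subsequence, $\int_0^1|Db^k-Db|(z(t))\,dt\to0$ for almost every $x$. For these $x$, the function $b\circ z$ is absolutely continuous with derivative $Db(z)b(z)$. By Gronwall's lemma, either $b(z(t))\ne0$ for all $t$, or $b(x)=0$. Let $\gamma$ be any trajectory with $\gamma(0)=x$.

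\textsc{Case 1:} $b\circ z$ does not vanish. Let $t_0$ be the largest time up to which $\gamma$ and $z$ agree, and suppose that $t_0<1$. Some component $b_i$ is bounded away from zero near $z(t_0)$. For a short time, both curves can therefore be parametrized by $s=x_i$, and they solve $dy/ds=b(y)/b_i(y)$. By \eqref{slice}, their distance $\delta(s)$ satisfies $|\delta'|\le CG_i(z)\,\omega_\Phi(\delta)$ almost everywhere on $\{\delta>0\}$, and $G_i(z)$ is integrable in $s$. As in the proof of Theorem~\ref{t:unique}, we get $\delta=0$. Since $dt/ds=1/b_i$, the curves also agree as functions of $t$ beyond $t_0$. This is a contradiction, and so $\gamma=z$.

\textsc{Case 2:} $b(x)=0$. By Lebesgue's theorem and the $L^1$-differentiability of Sobolev functions \cite[Section~6.1]{EG}, we may assume that
\[
\int_{B(x,r)}\Bigl(\frac{|b|}r+\Phi(|Db|)\Bigr)\,dy\le Cr^{n+1}\qquad\text{for }0<r<1,
\]
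where constants may now depend on $x$ as well. Let $r$ be small. For $r<s<2r$, the boundary of $Q(x,s)$ is covered by $2(n+1)$ closed $n$-dimensional balls of radius $2\sqrt n\,r$. They are centered at the points $x\pm se_i$ and are orthogonal to $e_i$. By Fubini's theorem and Chebyshev's inequality, there is a Borel set $E_r\subset(r,2r)$ with $|E_r|\ge r/2$ such that, for $s\in E_r$, the field $b$ is Sobolev on each of these balls and the integral of $|b|/r+\Phi(|Db|)$ over each of them is at most $Cr^n$. Lemma~\ref{l:osc} shows that
\[
|b|\le C(r+\omega_\Phi(r))\le C\omega_\Phi(r)\qquad\text{on }\partial Q(x,s),\ s\in E_r.
\]
Suppose that $\gamma$ is not constant. The range of the Lipschitz function $f=|\gamma-x|_\infty$ then contains $E_r$ for all small $r$. Hence
\[
\frac r2\le\int_{f^{-1}(E_r)}|f'|\,dt\le C\omega_\Phi(r)\,|f^{-1}(E_r)|.
\]
The sets $f^{-1}(E_r)\subset[0,1]$ with $r=2^{-k}$ are pairwise disjoint. Thus $\sum_k2^{-k}/\omega_\Phi(2^{-k})<\infty$, contrary to \eqref{osgood}. So the constant curve is the only trajectory.
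\end{proof}

\section{Integrable solutions of the continuity equation}\label{s:densities}
The trajectories of Example~\ref{e:main} carry singular measures. To finish the proof of Theorem~\ref{t:main}, we arrange that the mass is spread over finitely many cubes at almost every time.

\begin{theorem}\label{t:dens}
Suppose that {\rm(a)} fails. Then there is a divergence-free field $b$, vanishing outside $Q(0,1)$ and satisfying $[b_t]_\omega+\int\Phi(|Db_t|)\,dx\le C$ for all $t$, such that the continuity equation has two different nonnegative solutions in $L^\infty(0,1;L^1)$ with initial value $2^{-n}\one_{Q(0,1)}$.
\end{theorem}

We keep the notation of Section~\ref{s:example} and begin with a finite version of the construction.

\begin{lemma}\label{l:move}
Let $0\le i<l$ be integers and $\lambda,\lambda'\in(0,1]$. For $\sigma=(\sigma_{i+1},\dots,\sigma_l)\in\Sigma^{l-i}$ let $y_\sigma=\sum_{j=i+1}^lh_j\sigma_j$. Then there are a number $s_0>0$, Lipschitz curves $\gamma_\sigma$ from $\lambda y_\sigma$ to $\lambda'y_\sigma$, and a divergence-free field $u$, all on a time interval of length $2000I_i$, with the following properties.
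\begin{enumerate}
\item[(i)] The field $u_t$ vanishes outside $Q(0,\max\{\lambda,\lambda'\}h_i)$, and
\[
[u_t]_\omega\le C,\qquad\int\Phi(|Du_t|)\,dx\le C2^{-ni}.
\]
\item[(ii)] At each time the cubes $Q(\gamma_\sigma(t),s_0)$ are pairwise disjoint. At almost every time, $u_t=\gamma_\sigma'(t)$ on $Q(\gamma_\sigma(t),s_0)$ for all $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call positive numbers $\eta_{i+1},\dots,\eta_l$ \emph{admissible} if $\eta_j<h_j$ for all $j$ and $w_j(\eta_{j+1})\le w_j(\eta_j)/64$ for $i<j<l$. For such numbers we put $d_j=h_j$ for $j\le i$, $d_j=0$ for $j>l$, and
\[
d_j(t)=\max\{\eta_j,\,D_j(t-t_j+t_{i+1})\}\qquad\text{for }i<j\le l.
\]
This is a schedule, by Subsection~\ref{ss:point} and admissibility. It is constant outside the time interval $[0,1000I_i]$. Its field consists of $2^{ni}$ translates, with disjoint supports, of one field $u^0$ that vanishes outside $Q(0,h_i)$. By Subsections~\ref{ss:energy} and~\ref{ss:modulus}, we have $[u^0_t]_\omega\le C$ and $\int\Phi(|Du_t^0|)\,dx\le C2^{-ni}$.

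The radii of the terms that are ever active are bounded away from zero, because $w_j(s)>w_j(\eta_j)/16$. Let $s_1\le\eta_l$ be less than half of their infimum. The cubes of radius $s_1$ centered at the points $\sum_{i<j\le l}d_j(t)\sigma_j$ are pairwise disjoint. By \eqref{amp} and \eqref{range}, the field $u^0_t$ equals the velocity of the center on each of them. The centers move from $\sum\eta_j\sigma_j$ to $y_\sigma$. The rescaled field $\lambda u^0(t,x/\lambda)$ obeys the same bounds, since $\lambda\omega(h/\lambda)\le\omega(h)$.

Now choose $\eps_{i+1},\dots,\eps_l$ successively so small that both $(\eps_j/\lambda)$ and $(\eps_j/\lambda')$ are admissible. We first run the field for $(\eps_j/\lambda)$, rescaled by $\lambda$, backwards in time. It moves $\lambda y_\sigma$ to $\sum\eps_j\sigma_j$. Then we run the field for $(\eps_j/\lambda')$, rescaled by $\lambda'$, forwards. It moves $\sum\eps_j\sigma_j$ to $\lambda'y_\sigma$.
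\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dens}]
Choose integers $0=i_0<i_1<\cdots$ with $i_m\ge2m$ and $\sum_m2^mI_{i_m}<\infty$. Set
\[
\ell_m=2000I_{i_m},\qquad T_m=\sum_{k\ge m}2^{k-m}\ell_k.
\]
Then $T_m=T_{m+1}+\ell_m+T_{m+1}$ and $2^mT_m\to0$. We work on the time interval $[0,T_0]$, which can be rescaled to $[0,1]$ at the end.

A \emph{configuration} of order $m$ and scale $\lambda\in(0,1]$ is a family of $2^{ni_m}$ pairwise disjoint cubes of radius $\lambda h_{i_m}$ in $Q(0,1)$. Its \emph{density} is the uniform probability density on their union. A \emph{task} of order $m$ consists of a time interval of length $T_m$ and of an initial and a final configuration of order $m$ with the same centers.

Consider a task of order $m$ with initial scale $\lambda$ and final scale $\lambda'$. We apply Lemma~\ref{l:move} with $i=i_m$ and $l=i_{m+1}$, and we choose $0<\kappa\le\min\{\lambda,\lambda',s_0\}$. Below, $z$ runs through the centers of the task and $\sigma$ through $\Sigma^{l-i}$. The cubes $Q(z+\lambda y_\sigma,\lambda h_l)$ subdivide the initial configuration and have the same density. Likewise, the cubes $Q(z+\lambda'y_\sigma,\lambda'h_l)$ subdivide the final one. We split the task into three consecutive parts:
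\begin{enumerate}
\item a task of order $m+1$, from the cubes $Q(z+\lambda y_\sigma,\lambda h_l)$ to the cubes $Q(z+\lambda y_\sigma,\kappa h_l)$;
\item a \emph{move} of duration $\ell_m$;
\item a task of order $m+1$, from the cubes $Q(z+\lambda'y_\sigma,\kappa h_l)$ to the cubes $Q(z+\lambda'y_\sigma,\lambda'h_l)$.
\end{enumerate}
During the move we let $b_t(x)=\sum_zu_t(x-z)$, and we let $\rho_t$ be the density of the cubes $Q(z+\gamma_\sigma(t),\kappa h_l)$. The $2^{ni_m}$ summands of $b_t$ are supported in disjoint cubes. So Lemma~\ref{l:move}(i) gives the required bounds for $b_t$. By Lemma~\ref{l:move}(ii), the function $\rho$ solves the continuity equation during the move.

We start from the task of order $0$ that leads from $Q(0,1)$ to $Q(0,1/2)$ during $[0,T_0]$, and we split all tasks in this way. There are $2^m$ tasks of order $m$, of total duration $2^mT_m\to0$. Hence the moves fill $[0,T_0]$ up to a null set, on which we put $b=0$. The field $b$ is bounded, and $\rho_t$ is a probability density for almost every $t$.

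Let $\psi\in C_c^\infty(\R\times\R^n)$ and fix $m$. The tasks of order $m$ and the moves of lower order partition $[0,T_0]$, and the densities agree at the common endpoints. The two configurations of a task have the same centers. So the integral of $\psi$ against the density changes by at most $C(\psi)(T_m+h_{i_m})$ across a task of order $m$. Across a move, it changes by the integral of $(\partial_t\psi+b\cdot\nabla\psi)\rho$. Let $\rho_0$ and $\rho_{T_0}$ be the densities of $Q(0,1)$ and $Q(0,1/2)$. Summing over the partition, we see that
\[
\Bigl|\int\psi(T_0,\cdot)\rho_{T_0}\,dx-\int\psi(0,\cdot)\rho_0\,dx-\int_0^{T_0}\!\!\int(\partial_t\psi+b\cdot\nabla\psi)\rho\,dx\,dt\Bigr|
\]
is at most $C(\psi)2^m(T_m+h_{i_m})$. This tends to zero as $m\to\infty$. Therefore $\rho$ is a solution with initial value $\rho_0=2^{-n}\one_{Q(0,1)}$.

Since $b$ is divergence-free and vanishes outside $Q(0,1)$, the stationary density $\rho_0$ is a solution as well. The two solutions have different final values, so they are distinct.
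\end{proof}

\end{document}
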